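\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Bartnik's rigidity problem for the Hawking mass]{A solution of Bartnik's rigidity problem\\ for the Hawking mass of stable CMC spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\Delta u=6(1-e^u)$ has no nonzero solution on the round two-sphere. It follows that a compact three-manifold of nonnegative scalar curvature, bounded by a stable sphere of positive constant mean curvature and zero Hawking mass, is a Euclidean ball. This solves a problem posed by Bartnik in 2002, with no symmetry or smallness assumption. We also prove a quantitative version with the optimal exponent. If a stable CMC sphere has small Hawking mass relative to its area radius, then it is nearly round, and its Bartnik mass is at most a universal constant times its Hawking mass.
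\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a smooth two-sided sphere in a Riemannian three-manifold with scalar curvature $R\ge-6\kappa$, where $\kappa\in\{0,1\}$. Write $|\Sigma|=4\pi r^2$. The Hawking mass of $\Sigma$ is
\[
m_H(\Sigma)=\frac r2\Big(1-\frac1{16\pi}\int_\Sigma (H^2-4\kappa)\,dA\Big).
\]
A constant mean curvature (CMC) surface is \emph{stable} if its Jacobi operator $-\Delta_\Sigma-|\mathrm{II}|^2-\Ric(\nu,\nu)$ is nonnegative on functions of mean zero. Christodoulou and Yau \cite{CY} proved that stable CMC spheres have $m_H\ge0$. In his 2002 ICM address, Bartnik \cite[p.~235]{Ba} raised the problem of rigidity in this inequality: does $m_H=0$ force the enclosed region to be flat?

\subsection*{Previous results}
Sun \cite{Sun} reduced the problem to showing that the mean field equation
\begin{equation}\label{MF}
\Delta u=\lambda(1-e^u)\qquad\text{on the unit sphere }(S^2,g_*)
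\end{equation}
has only the zero solution when $\lambda=6$. This was known under each of the following additional hypotheses.
\begin{itemize}
\item $u$ is small (Sun \cite{Sun}).
\item $u$ is even, or axially symmetric, or $e^u\le2$ (Shi, Sun, Tian and Wei \cite{SSTW}, who conjectured the general case).
\item $e^u$ gives equal mass to every pair of opposite hemispheres (Gui, Hang, Moradifam and Wang \cite{GHMW}).
\item On every great circle, the normal derivative of $u$ vanishes somewhere (Gui and Moradifam \cite{GM26}, 2026).
\end{itemize}
For $2<\lambda\le4$, uniqueness is the theorem with which Gui and Moradifam \cite{GM} proved the Chang--Yang conjecture, using their sphere covering inequality. The case $\lambda=6$ is of a different nature, because nonzero solutions exist for all other $\lambda$ near $6$; see \cite[Section 6]{SSTW}.

\subsection*{New results}

\begin{thm}\label{A}
The only smooth solution of $\Delta u=6(1-e^u)$ on $S^2$ is $u=0$.
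\end{thm}

\begin{thm}\label{B}
Let $\Sigma$ be a stable CMC sphere with $m_H(\Sigma)=0$ in a three-manifold with $R\ge-6\kappa$. Then the induced metric on $\Sigma$ is round. If $\Sigma=\partial\Omega$ for a compact connected orientable domain $\Omega$, and $H>0$ with respect to the outward normal, then $\Omega$ is isometric to a geodesic ball in $\R^3$ if $\kappa=0$, and in $\mathbb H^3$ if $\kappa=1$.

The same holds if stability is replaced by the weaker assumption that the Jacobi operator has at most one negative eigenvalue.
\end{thm}

Behind Theorem \ref{B} is an intrinsic statement. For a metric $g$ on the sphere with Gauss curvature $K$, let $\mu_1(g)<\mu_2(g)$ be the first two eigenvalues of $L_g=-\Delta_g+K$. Let $\Lambda(g)\le\mu_2(g)$ be the infimum of the Rayleigh quotient of $L_g$ over functions of mean zero. If the area is $4\pi$, then Hersch's argument gives $\mu_2(g)\le3$; see \cite{He,EI}.

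Throughout, an integral sign with no domain denotes the \emph{average} with respect to the round measure.

\begin{thm}\label{C}
Let $g$ be a smooth metric of area $4\pi$ on the sphere.
\begin{enumerate}
\item[(i)] $\mu_2(g)=3$ if and only if $g$ is round.
\item[(ii)] For each $p\in(1,2)$ there are $\delta_0,C>0$, depending only on $p$, with the following property. If $\delta:=3-\Lambda(g)\le\delta_0$, then $g$ is isometric to $e^ug_*$, where
\[
\|u\|_{W^{1,p}}\le C\sqrt\delta,\qquad \int e^{16|u|}\le2,
\]
and moreover $\mu_1(g)\ge1-C\delta$.
\end{enumerate}
\end{thm}

A stable CMC sphere of area $4\pi$ has $\delta\le6m_H$, so (ii) is a quantitative form of rigidity. No bound on $K$ is assumed, and the exponent in $\sqrt\delta$ is optimal (Remark \ref{sharp}).

Now let $\kappa=0$. The Bartnik mass $m_B(\Sigma)$ is the infimum of the ADM masses of asymptotically flat three-manifolds with $R\ge0$ whose boundary is outer-minimizing and has the same metric and mean curvature as $\Sigma$. By Huisken and Ilmanen \cite{HI}, $m_B\ge m_H$. Known upper bounds for CMC spheres contain a further term measuring how far the metric is from being round \cite{CCMM,LS,MWX}. There is also the bound $m_B\le r/2$ when $\mu_1\ge0$ \cite{CH}. We show that for stable spheres the Hawking mass alone suffices.

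\begin{thm}\label{D}
There are universal constants $\varepsilon_0,C>0$ with the following property. Let $\Sigma$ be a stable CMC sphere with $H>0$ and $m_H(\Sigma)\le\varepsilon_0r$ in a three-manifold with $R\ge0$. Then the metric and mean curvature of $\Sigma$ are the boundary data of a scalar-flat, asymptotically flat manifold that is foliated by mean-convex spheres and has ADM mass at most $Cm_H(\Sigma)$. In particular,
\[
m_H(\Sigma)\le m_B(\Sigma)\le C\,m_H(\Sigma).
\]
\end{thm}

This gives a Penrose-type inequality for the Hawking mass, with no smallness assumption.

\begin{cor}\label{E}
Let $\Omega$ be a compact connected orientable three-manifold with $R\ge0$ and $\partial\Omega=\Sigma\sqcup\Sigma_h$. Suppose that $\Sigma$ is a stable CMC sphere with $H>0$, and that $\Sigma_h$ is minimal and has least area among the surfaces in $\Omega$ enclosing it. Then
\[
\sqrt{|\Sigma_h|/16\pi}\le C\,m_H(\Sigma)
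\]
for a universal constant $C$.
\end{cor}

Our constants come from a compactness argument and are not explicit. We do not address the further conjecture in \cite{SSTW} that solutions of \eqref{MF} with $4<\lambda<6$ are axially symmetric.

\subsection*{Method}
A solution of \eqref{MF} defines a Hermitian metric on the line bundle $\mathcal O(3)$ with curvature proportional to $e^u$. When $\lambda=6$, H\"ormander's $L^2$ estimate \cite{Ho} for this metric becomes a weighted inequality for spinors with a constant potential. We find two eigenspinors of the round sphere that are admissible in this inequality and whose integrands cancel pointwise. Both must give equality, and this forces $u$ to be constant. The two factorizations in Proposition \ref{key} resemble the Laplace chains of Novikov and Veselov \cite{NV}.

Theorem \ref{C} uses a variant of Hersch's balancing argument in which the weight is a ground state depending on the conformal gauge. Theorem \ref{D} uses Bartnik's parabolic construction \cite{Ba93} along an area-preserving path of metrics, as in \cite{MS,LS}. By following the mean of the logarithm of the lapse, we need only integral and spectral bounds on the path.

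\section{Proof of Theorem \ref{A}}

Let $u$ solve \eqref{MF} with $\lambda>2$, and put $\rho=e^u$. Then
\begin{equation}\label{KW}
\int\rho=1,\qquad \int\rho\,x_i=0\quad(i=1,2,3).
\end{equation}
The first identity follows by integrating \eqref{MF}. For the second, the Kazdan--Warner identity $\int\Delta u\,\langle\nabla u,\nabla x_i\rangle=0$ (see \cite{KW}) gives $\int ux_i=\int\rho x_i$. Multiplying \eqref{MF} by $x_i$ gives $2\int ux_i=\lambda\int\rho x_i$. Since $\lambda\ne2$, both integrals vanish.

\subsection{Calculus on the Hopf bundle}
Let $S^3=\{(z,w)\in\C^2:|z|^2+|w|^2=1\}$. We regard functions on $S^2$ as functions on $S^3$ through the Hopf map
\[
x_1+ix_2=2z\bar w,\qquad x_3=|z|^2-|w|^2,
\]
which preserves averages. Let $\Gamma_k$ be the space of smooth $f:S^3\to\C$ with $f(e^{i\theta}z,e^{i\theta}w)=e^{ik\theta}f(z,w)$. These are the sections of $\mathcal O(k)\to S^2$. The complex vector fields
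\[
E=z\,\partial_{\bar w}-w\,\partial_{\bar z},\qquad F=\bar w\,\partial_z-\bar z\,\partial_w
\]
are tangent to $S^3$ and divergence free. They map $\Gamma_k$ to $\Gamma_{k+2}$ and $\Gamma_{k-2}$ respectively. Direct computation gives
\[
\overline{Ef}=-F\bar f,\qquad E^*=F,\qquad [E,F]=k\ \text{ on }\Gamma_k.
\]
On $\Gamma_0$ we have $EF=FE=-\Delta$; for example, $Ex_3=-2zw$ and $FEx_3=2x_3$. For real $f\in\Gamma_0$ we have $|Ef|=|Ff|=|\nabla f|$.

The operator $E:\Gamma_k\to\Gamma_{k+2}$ is the Cauchy--Riemann operator of $\mathcal O(k)$. It is elliptic. For $k\ge0$ its kernel is the space $P_k$ of homogeneous holomorphic polynomials of degree $k$ in $(z,w)$.

For real $v\in\Gamma_0$, define
\[
E_v=e^{v/2}Ee^{-v/2}=E-\tfrac12(Ev),\qquad E_v^*=e^{-v/2}Fe^{v/2}=F+\tfrac12(Fv).
\]
On $\Gamma_k$ we have $[E_v,E_v^*]=k+\frac12(EFv+FEv)=k-\Delta v$. This gives the Bochner--Kodaira identity
\begin{equation}\label{BK}
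\int|E_v^*f|^2=\int|E_vf|^2+\int(k-\Delta v)|f|^2\qquad(f\in\Gamma_k).
\end{equation}

\subsection{A weighted inequality}

\begin{prop}\label{key}
Let $n\ge2$ be an integer and let $b=(1-n/\lambda)u$. For $\xi\in\Gamma_{n-2}$ set
\[
q(\xi)=\int e^b\Big(|F\xi|^2-(\lambda-2)|\xi|^2+(\lambda-2n)\rho|\xi|^2\Big).
\]
Suppose that $\int\rho\,\xi\bar f=0$ for all $f\in P_{n-2}$. Then $q(\xi)\ge0$. If moreover $q(\xi)=0$, then
\begin{equation}\label{EL}
E(e^bF\xi)=e^b\big(\lambda-2-(\lambda-2n)\rho\big)\xi .
\end{equation}
\end{prop}

\begin{proof}
Put $v=nu/\lambda=u-b$. By \eqref{MF},
\[
n-\Delta v=n\rho,\qquad \Delta b=(\lambda-n)(1-\rho).
\]
For any $\xi\in\Gamma_{n-2}$, let $\eta=e^{u-v/2}\xi$. We claim that
\begin{equation}\label{forms}
q(\xi)=\int\big(\rho^{-1}|E_v\eta|^2-n|\eta|^2\big).
\end{equation}
Indeed, with $\zeta=e^{b/2}\xi$ we have
\[
\rho^{-1/2}E_v\eta=e^{-b/2}E(e^b\xi)=E_{-b}\zeta,\qquad |\eta|^2=\rho|\zeta|^2,\qquad E_{-b}^*\zeta=e^{b/2}F\xi .
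\]
By \eqref{BK} with weight $-b$ and $k=n-2$, the right side of \eqref{forms} equals
\[
\int e^b\Big(|F\xi|^2-(n-2+\Delta b+n\rho)|\xi|^2\Big).
\]
Since $n-2+\Delta b+n\rho=\lambda-2-(\lambda-2n)\rho$, the claim follows.

The hypothesis on $\xi$ says exactly that $\eta$ is orthogonal to $e^{v/2}P_{n-2}=\ker E_v$. By ellipticity, $\eta=E_v^*s$ for some $s\in\Gamma_n$. Using \eqref{BK} with weight $v$ and $k=n$, we get
\[
\int(E_v\eta)\bar s=\int|\eta|^2=\int|E_vs|^2+n\int\rho|s|^2 .
\]
Expanding the square and using these two equalities gives
\[
\int\rho^{-1}|E_v\eta-n\rho s|^2+n\int|E_vs|^2=\int\big(\rho^{-1}|E_v\eta|^2-n|\eta|^2\big)=q(\xi).
\]
Hence $q(\xi)\ge0$.

If $q(\xi)=0$, then $E_v\eta=n\rho s$, and so $E_v^*(\rho^{-1}E_v\eta)=n\eta$. Thus $\eta$ lies in the null space of the Hermitian form on the right of \eqref{forms}, considered on all of $\Gamma_{n-2}$. Since \eqref{forms} holds without any constraint, polarization shows that $\xi$ lies in the null space of $q$. This is \eqref{EL}.
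\end{proof}

\subsection{Two spinors}

\begin{proof}[Proof of Theorem \ref{A}]
Take $\lambda=6$ and $n=3$ in Proposition \ref{key}. For $\xi\in\Gamma_1$ it says that
\begin{equation}\label{six}
q(\xi)=\int e^{u/2}\big(|F\xi|^2-4|\xi|^2\big)\ge0\qquad\text{if}\quad\int\rho\,\xi\bar z=\int\rho\,\xi\bar w=0 .
\end{equation}
After a rotation of $S^2$, we may assume that the symmetric matrix $\big(\int\rho\,x_ix_j\big)$ is diagonal. Choose real numbers $(\alpha,\beta)\ne(0,0)$ with
\begin{equation}\label{ab}
\alpha\int\rho\,(x_1^2-x_2^2)+\beta\int\rho\,(3x_3^2-1)=0 .
\end{equation}
Define $\xi_1,\xi_2\in\Gamma_1$ by
\[
\xi_1=\alpha z^2\bar w+\beta w\,(|w|^2-2|z|^2),\qquad
\xi_2=\alpha w^2\bar z+\beta z\,(|z|^2-2|w|^2).
\]
Using $2|z|^2=1+x_3$ and $2|w|^2=1-x_3$, we find
\begin{align*}
4\xi_1\bar z&=\alpha(1+x_3)(x_1+ix_2)-\beta(1+3x_3)(x_1-ix_2),\\
4\xi_1\bar w&=\alpha(x_1+ix_2)^2+\beta(3x_3^2-2x_3-1).
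\end{align*}
Both expressions integrate to zero against $\rho$, by \eqref{KW}, \eqref{ab} and the vanishing of the off-diagonal moments. Exchanging $z$ and $w$ exchanges $\xi_1$ and $\xi_2$, and changes the signs of $x_2$ and $x_3$. So $\xi_2\bar w$ and $\xi_2\bar z$ integrate to zero against $\rho$ for the same reasons. By \eqref{six}, $q(\xi_1)\ge0$ and $q(\xi_2)\ge0$.

On the other hand, differentiation gives
\[
F\xi_1=2\alpha z\bar w^2+2\beta\bar z\,(|z|^2-2|w|^2)=2\bar\xi_2,\qquad F\xi_2=-2\bar\xi_1 .
\]
Therefore
\[
\big(|F\xi_1|^2-4|\xi_1|^2\big)+\big(|F\xi_2|^2-4|\xi_2|^2\big)=0
\]
at every point, and so $q(\xi_1)=q(\xi_2)=0$. By \eqref{EL},
\[
E(e^{u/2}F\xi_1)=4e^{u/2}\xi_1 .
\]
But $EF\xi_1=2E\bar\xi_2=-2\overline{F\xi_2}=4\xi_1$. It follows that $(Eu)\,\bar\xi_2=0$. The function $\xi_2$ is real analytic and not identically zero on $S^3$, so $|\nabla u|=|Eu|$ vanishes on a dense set. Hence $u$ is constant, and $u=0$ by \eqref{KW}.
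\end{proof}

\begin{remark}
The case $n=2$ gives a short proof of the uniqueness theorem of \cite{GM} for $2<\lambda\le4$. By \eqref{KW} we may take $\xi=x_i$, and
\[
0\le\sum_iq(x_i)=(\lambda-4)\int e^b(e^u-1)=(\lambda-4)\int(e^b-1)(e^u-1).
\]
Since $b$ is a positive multiple of $u$, this forces $u=0$ if $\lambda<4$. If $\lambda=4$, then \eqref{EL} gives $(Eu)(Fx_i)=0$ for each $i$, and again $u=0$.
\end{remark}

\section{A conformal gauge, and rigidity}

For $g=e^ug_*$ we have $Ke^u=1-\frac12\Delta u$. So the Rayleigh quotient of $L_g$ is $Q_u(f)/\int e^uf^2$, where
\[
Q_u(f)=\int\Big(|\nabla f|^2+\big(1-\tfrac12\Delta u\big)f^2\Big).
\]

\begin{lemma}\label{gauge}
Let $(\Sigma,g)$ be a sphere of area $4\pi$, and let $\omega$ be a smooth positive function on $\Sigma$. There are a conformal identification of $\Sigma$ with $S^2$, under which $g=e^ug_*$, a number $\sigma$, and a smooth function $\phi=e^\psi$ with $\int\psi=0$, such that
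\[
-\Delta\phi+\big(3-\tfrac12\Delta u\big)\phi=\sigma e^u\phi,\qquad \int\omega\phi\,x_i\,e^u=0\quad(i=1,2,3).
\]
\end{lemma}

\begin{proof}
Fix a conformal diffeomorphism $\Theta:\Sigma\to S^2$. For $a$ in the open unit ball of $\R^3$, let
\[
\Theta_a=a+\frac{1-|a|^2}{|\Theta+a|^2}\,(\Theta+a).
\]
This is again a conformal diffeomorphism onto $S^2$. As $a\to a_0\in S^2$, it converges to the constant $a_0$ almost everywhere, and hence in $L^2(g)$.

Let $\phi_a>0$ be the first eigenfunction of $L_g+|d\Theta_a|_g^2$, normalized in $L^2(g)$. It depends continuously on $a$. Testing with a constant shows that the eigenvalue is at most $(4\pi+8\pi)/4\pi=3$. Hence $\int_\Sigma|d\phi_a|_g^2\,dA\le3+\max|K|$, and the family $\{\phi_a\}$ is precompact in $L^2(g)$. In particular $\int_\Sigma\omega\phi_a\,dA$ is bounded away from zero.

By the Cauchy--Schwarz inequality, the map
\[
a\longmapsto\int_\Sigma\omega\phi_a\Theta_a\,dA\Big/\int_\Sigma\omega\phi_a\,dA
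\]
extends continuously to the closed ball as the identity on the boundary. It therefore vanishes at some interior point $a$. Identify $\Sigma$ with $S^2$ by $\Theta_a$, so that $|d\Theta_a|^2_g=2e^{-u}$, and let $\phi$ be the appropriate multiple of $\phi_a$.
\end{proof}

Dividing the equation for $\phi$ by $\phi$, and then integrating, gives
\begin{equation}\label{approx}
-\Delta(u+2\psi)=2\sigma e^u+2|\nabla\psi|^2-6,\qquad \int|\nabla\psi|^2=3-\sigma .
\end{equation}
An integration by parts gives, for every smooth $f$,
\begin{equation}\label{ground}
Q_u(f)=\int\big(|\nabla f-f\nabla\psi|^2-2f^2+\sigma e^uf^2\big).
\end{equation}
In particular, for a unit vector $a\in\R^3$ and $f=\phi\,(a\cdot x)$,
\begin{equation}\label{linear}
Q_u(f)=\int\phi^2\big(1-3(a\cdot x)^2\big)+\sigma\int e^uf^2 .
\end{equation}
Summing over an orthonormal basis gives $\sum_iQ_u(\phi x_i)=\sigma\int e^u\phi^2$. The functions $\phi x_i$ are orthogonal to $\omega$ in $L^2(g)$. Therefore
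\begin{equation}\label{sigma}
\begin{aligned}
\Lambda(g)&\le\sigma\le3&&\text{if }\omega=1,\\
\mu_2(g)&\le\sigma\le3&&\text{if $\omega$ is the first eigenfunction of }L_g .
\end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem \ref{C}(i)]
The round metric has $\mu_2=3$. Conversely, suppose that $\mu_2(g)=3$, and let $\omega$ be the first eigenfunction. Then $\sigma=3$. By \eqref{approx}, $\psi=0$ and $\Delta u=6(1-e^u)$, which is Sun's reduction. Theorem \ref{A} gives $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By the Gauss equation,
\begin{equation}\label{gauss}
|\mathrm{II}|^2+\Ric(\nu,\nu)=\tfrac12R+\tfrac12|\mathring{\mathrm{II}}|^2+\tfrac34H^2-K\ge\tfrac34(H^2-4\kappa)-K .
\end{equation}
The Jacobi operator has at most one negative eigenvalue, so the induced metric $g$ satisfies $\mu_2(g)\ge\frac34(H^2-4\kappa)$. If $m_H=0$, the right side equals $3/r^2$. Theorem \ref{C}(i), applied to $r^{-2}g$, shows that $g$ is round.

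If $H>0$, then $H=2\sqrt{\kappa+r^{-2}}$. We conclude by the following known result (\cite{Miao,ST} for $\kappa=0$, and \cite[Theorem 3.8]{ST07} for $\kappa=1$). A compact connected orientable three-manifold with $R\ge-6\kappa$, whose boundary is a round sphere of radius $r$ with mean curvature $2\sqrt{\kappa+r^{-2}}$, is a geodesic ball in the simply connected space of curvature $-\kappa$.
\end{proof}

\section{Quantitative rigidity}

We prove Theorem \ref{C}(ii). We may assume $p\ge15/8$, so that $W^{1,p}\subset L^{30}$. Use the gauge of Lemma \ref{gauge} with $\omega=1$. By \eqref{approx} and \eqref{sigma},
\begin{equation}\label{psi}
\int|\nabla\psi|^2=3-\sigma\le\delta,\qquad 0\le\sigma-\Lambda(g)\le\delta .
\end{equation}
Assume $\delta\le1$. By Trudinger's inequality, $\phi$ and $\phi^{-1}$ are uniformly bounded in $L^m$ for each finite $m$. The Sobolev and H\"older inequalities then give
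\begin{equation}\label{phi}
\|\phi^2-1\|_2\le C\sqrt\delta,\qquad\|\phi^2-1-2\psi\|_1\le C\delta .
\end{equation}

\subsection*{Step 1: compactness}
\emph{For any sequence of metrics with $\delta_j\to0$, we have $u_j\to0$ in $W^{1,p}$ and $\int e^{16|u_j|}\to1$.}

It suffices to prove this along a subsequence. So assume that the probability densities $e^{u_j}$ converge weakly to a measure $\mathfrak m$. Let $f$ be smooth, with $\mathfrak m(f)=0$. Use $f-\int fe^{u_j}$ as a test function for $\Lambda(g_j)$. By \eqref{ground} and \eqref{psi}, in the limit we obtain
\[
\int|\nabla f|^2\ge2\int f^2 .
\]
Suppose that $\mathfrak m$ has an atom at $x_0$. Points have zero capacity, so there are smooth $\chi_k\ge0$ with $\chi_k(x_0)=1$ and $\|\chi_k\|_{W^{1,2}}\to0$. Then $f=1-\chi_k/\mathfrak m(\chi_k)$ violates the last inequality for large $k$. Hence $\mathfrak m$ has no atoms.

We now argue as Brezis and Merle do \cite{BM}. Put $U_j=u_j+2\psi_j$ and $h_j=2\sigma_je^{u_j}+2|\nabla\psi_j|^2\ge0$. Then $-\Delta U_j=h_j-6$, $\int h_j=6$, and $h_j\rightharpoonup6\mathfrak m$. Green's formula reads
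\[
U_j(x)-\int U_j=2\int\log\frac2{|x-y|}\,h_j(y)\,dy-C_0
\]
with an absolute constant $C_0$. In particular, the left side is at least $-C_0$.

Fix $m\ge1$. Since $\mathfrak m$ has no atoms, there is $s>0$ such that, for large $j$, the density $h_j$ gives mass at most $1/(2m)$ to every ball of radius $s$. Apply Jensen's inequality to the measure $2m\,h_j\,dy$ on $B_s(x)$, which has mass at most one. This gives
\[
\exp\Big(m\Big(U_j(x)-\int U_j\Big)\Big)\le C(m,s)\Big(1+\int\frac{h_j(y)}{|x-y|}\,dy\Big).
\]
The right side is bounded in $L^1$. Together with the bounds on $\phi_j^{\pm1}$, this shows that $\exp|u_j-\int u_j|$ is bounded in every $L^m$. Since $\int e^{u_j}=1$, the means $\int u_j$ are bounded. So $e^{|u_j|}$ is bounded in every $L^m$.

As $\Delta U_j$ is bounded in $L^1$, the sequence $U_j$ is precompact in $W^{1,p}$. Also $\psi_j\to0$ in $W^{1,2}$. Along a subsequence, then, $u_j\to u_\infty$ in $W^{1,p}$ and $e^{u_j}\to e^{u_\infty}$ in every $L^m$. By \eqref{approx}, $\Delta u_\infty=6(1-e^{u_\infty})$ weakly. Elliptic regularity and Theorem \ref{A} give $u_\infty=0$. The convergence of $\int e^{16|u_j|}$ follows by uniform integrability.

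\subsection*{Step 2: the rate}
By Step 1, if $\delta_0$ is small enough, then $\int e^{16|u|}\le2$, and $\varepsilon:=\|u\|_{W^{1,p}}$ is as small as we wish. H\"older's inequality gives
\begin{equation}\label{taylor}
\|e^u-1\|_4\le C\varepsilon,\qquad\|e^u-1-u\|_1\le C\varepsilon^2,\qquad\|e^u-1-u-\tfrac12u^2\|_1\le C\varepsilon^3 .
\end{equation}
Let $\Pi$ be the orthogonal projection onto $\ker(\Delta+6)$, the space of spherical harmonics of degree two. Rewrite \eqref{approx} as
\begin{equation}\label{lin}
-(\Delta+6)(u+2\psi)=6(e^u-1-u)-12\psi+\mathcal R,
\end{equation}
where $\mathcal R=2|\nabla\psi|^2-2(3-\sigma)e^u$ satisfies $\|\mathcal R\|_1\le4\delta$. Since $p<2$, we have the elliptic estimate $\|f-\Pi f\|_{W^{1,p}}\le C\|(\Delta+6)f\|_1$. Hence
\begin{equation}\label{perp}
\|u-\Pi u\|_{W^{1,p}}\le C(\varepsilon^2+\sqrt\delta).
\end{equation}

Next we show that $\Pi\psi$ is of order $\delta$. The functions $\phi\,(a\cdot x)$ have mean zero for $g$. So by \eqref{linear} and \eqref{psi}, every unit vector $a$ satisfies
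\[
\int\phi^2\big(1-3(a\cdot x)^2\big)\ge-\delta\int e^u\phi^2\ge-C\delta .
\]
Thus the trace-free symmetric matrix $\int\phi^2(I-3xx^T)$ has all its eigenvalues at least $-C\delta$, and so its norm is $O(\delta)$. This says that $\|\Pi(\phi^2)\|_2\le C\delta$. By \eqref{phi}, $\|\Pi\psi\|_2\le C\delta$. Applying $\Pi$ to \eqref{lin} and using \eqref{taylor}, we obtain
\begin{equation}\label{quad}
\|\Pi(u^2)\|_2\le C(\delta+\varepsilon^3).
\end{equation}

We now use an observation of Sun \cite{Sun}: there is $c>0$ such that $\|\Pi(Y^2)\|_2\ge c\|Y\|_2^2$ for all $Y\in\ker(\Delta+6)$. Indeed, write $Y=x^TSx$ with $S$ symmetric and trace free. Then $\Pi(Y^2)=\frac47\big(x^TS^2x-\frac13\tr S^2\big)$. This vanishes only if the three eigenvalues of $S$ have the same absolute value, which forces $S=0$. The inequality follows by homogeneity.

Take $Y=\Pi u$. By \eqref{perp}, $\|u^2-Y^2\|_1\le C\varepsilon(\varepsilon^2+\sqrt\delta)$. So \eqref{quad} gives $\|Y\|_2^2\le C(\delta+\varepsilon^3+\varepsilon\sqrt\delta)$. Combining this with \eqref{perp},
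\[
\varepsilon^2\le C(\delta+\varepsilon^3+\varepsilon\sqrt\delta).
\]
Since $\varepsilon$ is small, we conclude that $\varepsilon\le C\sqrt\delta$.

\subsection*{Step 3: the first eigenvalue}
Given a smooth $f$, write $f=\phi k$, and put $\bar k=\int k$ and $D=\int\phi^2|\nabla k|^2$. By \eqref{ground},
\[
Q_u(f)=D+\int Vk^2+(\sigma-2)\int e^uf^2,\qquad V=2(e^u-1)\phi^2 .
\]
By \eqref{phi}, \eqref{taylor} and Step 2,
\[
\|V\|_2\le C\sqrt\delta,\qquad\Big|\int V\Big|=2\Big|\int(e^u-1)(\phi^2-1)\Big|\le C\delta .
\]
The Sobolev and H\"older inequalities give
\[
\|k-\bar k\|_4\le C\|\nabla k\|_{4/3}\le C\|\phi^{-1}\|_4\sqrt D,\qquad
\bar k^2\le\int e^{-u}\phi^{-2}\int e^uf^2\le C\int e^uf^2 .
\]
For small $\delta$ it follows that
\[
\Big|\int Vk^2\Big|\le C\big(\delta\bar k^2+\sqrt\delta\,|\bar k|\sqrt D+\sqrt\delta\,D\big)\le D+C\delta\int e^uf^2 .
\]
Since $\sigma-2\ge1-\delta$, we get $Q_u(f)\ge(1-C\delta)\int e^uf^2$. This completes the proof of Theorem \ref{C}.\qed

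\begin{remark}\label{sharp}
Let $u=tY-\log\int e^{tY}$, where $Y\ne0$ is a spherical harmonic of degree two. Then $3-\frac12\Delta u-3e^u=O(t^2)$ uniformly. If $\int e^uf=0$, then $|\int f|\le C|t|\,\|f\|_2$. By the Poincar\'e inequality, $Q_u(f)-3\int e^uf^2\ge-Ct^2\|f\|_2^2$. So $\delta=O(t^2)$, while $u$ has size $|t|$. A small change of conformal gauge alters $u$ to leading order only by a harmonic of degree one. Hence the power $\sqrt\delta$ cannot be improved.
\end{remark}

\section{The Bartnik mass}

Call a smooth family of metrics $(g_t)_{t\ge0}$ on the sphere a \emph{rounding path} if its area form is independent of $t$, its area is $4\pi$, and $g_t$ is a fixed round metric for $t\ge1$. Write $\langle\cdot\rangle$ for the average with respect to this area form, and $\dot g=\partial_tg_t$.

\subsection{From a path to an extension}

\begin{prop}\label{ext}
Let $(g_t)$ be a rounding path, and let $H,\ell>0$ be constants with $H^2/4\ge\ell$ and $\mu_1(g_t)\ge\ell$ for all $t$. Put $\mathcal E(t)=\frac14\int_0^t\langle|\dot g|^2_{g_s}\rangle\,ds$. Then $(g_0,H)$ are the boundary data of a scalar-flat, asymptotically flat metric on $S^2\times[0,\infty)$, foliated by mean-convex spheres, with
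\[
m_{ADM}\le\sqrt e\,\big(1-\sqrt\ell\,e^{-\mathcal E(1)/2}\big).
\]
\end{prop}

\begin{proof}
Consider $\gamma=e^t(N^2dt^2+g_t)$, where $N$ is a positive function. Since $\tr\dot g=0$, the slices have
\[
H_t=e^{-t/2}N^{-1}>0,\qquad|\mathrm{II}|^2=\tfrac14H_t^2\,(2+|\dot g|^2).
\]
The variation formula for the mean curvature and the Gauss equation give
\begin{align*}
R_\gamma&=2e^{-t}N^{-1}L_{g_t}N-2H_t\,\partial_tH_t-H_t^2-|\mathrm{II}|^2\\
&=2e^{-t}N^{-2}\Big(NL_{g_t}N+\partial_t\log N-\tfrac14-\tfrac18|\dot g|^2\Big).
\end{align*}
So we must solve the parabolic problem
\begin{equation}\label{par}
\partial_t\log N=-NL_{g_t}N+\tfrac14+\tfrac18|\dot g|^2,\qquad N(\cdot,0)=1/H .
\end{equation}
A smooth positive solution exists for a short time. Let $\varphi_t>0$ be the normalized first eigenfunction of $L_{g_t}$, which is smooth in $t$. Then $k=N/\varphi_t$ satisfies
\[
\partial_tk=N^2\big(\Delta_{g_t}k+2g_t(\nabla\log\varphi_t,\nabla k)-\mu_1(g_t)k\big)+ck,
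\]
where $c=\frac14+\frac18|\dot g|^2-\partial_t\log\varphi_t$ is bounded. As $\mu_1>0$, the maximum principle bounds $k$ from above on bounded time intervals. The zeroth-order coefficient is then bounded, so $k$ is also bounded away from zero there. The Krylov--Safonov and Schauder estimates now give a smooth positive solution for all $t\ge0$.

For $t\ge1$, put $\varrho=e^{t/2}$. Then $\gamma=(2N)^2d\varrho^2+\varrho^2g_1$ is a scalar-flat quasi-spherical metric. By \cite[Theorem 2.1 and Lemma 4.2]{ST} (see also \cite{Ba93}), such a metric is asymptotically flat, and the quantity $\frac1{8\pi}\int_{S^2\times\{t\}}(2/\varrho-H_t)\,dA$ decreases to its ADM mass. Evaluating at $t=1$,
\begin{equation}\label{BY}
m_{ADM}\le\sqrt e\,\big(1-\langle(2N)^{-1}\rangle\big|_{t=1}\big).
\end{equation}

Let $y(t)=\exp\big(-2\langle\log2N\rangle\big)$. By Jensen's inequality,
\[
\langle(2N)^2\rangle\ge1/y,\qquad\langle(2N)^{-1}\rangle\ge\sqrt y .
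\]
Average \eqref{par} and use $\langle NL_{g_t}N\rangle\ge\ell\langle N^2\rangle$. This gives
\[
y'\ge\tfrac12\ell-\tfrac12y-\mathcal E'y,\qquad\text{and hence}\qquad(ye^{\mathcal E})'\ge\tfrac12(\ell-ye^{\mathcal E}).
\]
Since $y(0)=H^2/4\ge\ell$, we get $y(1)\ge\ell e^{-\mathcal E(1)}$. Inserting this in \eqref{BY} proves the proposition.
\end{proof}

\subsection{Construction of the path}

\begin{prop}\label{path}
There are universal constants $\delta_1,C>0$ with the following property. If $g$ has area $4\pi$ and $\delta=3-\Lambda(g)\le\delta_1$, then there is a rounding path with $g_0=g$ and
\[
\mu_1(g_t)\ge1-C\delta,\qquad\langle|\dot g|^2\rangle\le C\delta\qquad\text{for all }t .
\]
\end{prop}

\begin{proof}
Write $g=e^ug_*$ as in Theorem \ref{C}(ii) with $p=15/8$. For small $\delta_1$ we have $0<\mu_1(g)\le1$, where the upper bound comes from testing with a constant. Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi(0)=1$ and $\chi=0$ on $[\frac12,\infty)$. Set
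\[
u_\tau=\chi(\tau)\,e^{\tau\Delta}u,\qquad Z_\tau=\int e^{u_\tau},\qquad v_\tau=u_\tau-\log Z_\tau,\qquad\tilde g_\tau=e^{v_\tau}g_* .
\]
By \eqref{taylor}, $0\le-\int u=\int(e^u-1-u)\le C\delta$. Jensen's inequality then gives
\begin{equation}\label{Z}
1-C\delta\le Z_\tau\le1,\qquad\int e^{16|v_\tau|}\le C .
\end{equation}

\emph{The eigenvalue.} The function $e^{\tau\Delta}u$ is an average of rotations of $u$, with respect to the heat kernel of $SO(3)$. The form $Q_u$ is affine in $u$, and is unchanged when a constant is added to $u$. Also $Q_0(f)\ge\int f^2$. By convexity of the exponential,
\[
Q_{v_\tau}(f)\ge\mu_1(g)\int\big(\chi\,e^{\tau\Delta}(e^u)+1-\chi\big)f^2\ge\mu_1(g)\int e^{u_\tau}f^2 .
\]
Therefore $\mu_1(\tilde g_\tau)\ge\mu_1(g)Z_\tau\ge1-C\delta$.

\emph{The area form.} We use Moser's trick, as in \cite{MS}. Write $v=v_\tau$. Solve $\Delta\theta=-e^v\partial_\tau v$ with $\int\theta=0$, which is possible because $\int e^v=1$ for all $\tau$. Let $\Psi_\tau$ be the flow of the time-dependent vector field $X=e^{-v}\nabla\theta$, and put $\hat g_\tau=\Psi_\tau^*\tilde g_\tau$. Then
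\[
\partial_\tau\hat g_\tau=\Psi_\tau^*\big((\partial_\tau v)\tilde g_\tau+\mathcal L_X\tilde g_\tau\big).
\]
The tensor in parentheses is trace free, because $\operatorname{div}_{\tilde g_\tau}X=-\partial_\tau v$. So the area form of $\hat g_\tau$ is constant. The same tensor equals $e^v$ times the trace-free part of $\mathcal L_Xg_*$. Its $\tilde g_\tau$-norm is therefore at most
\[
2|\nabla X|\le2e^{-v}\big(|\nabla^2\theta|+|\nabla v||\nabla\theta|\big).
\]

\emph{The speed.} By the Calder\'on--Zygmund estimate, the Sobolev embedding and \eqref{Z},
\[
\|\nabla^2\theta\|_{5/2}+\|\nabla\theta\|_\infty\le C\|e^v\|_{15}\|\partial_\tau v\|_3\le C\|\partial_\tau u_\tau\|_3 .
\]
Here we used $\partial_\tau v=\partial_\tau u_\tau-\int e^v\partial_\tau u_\tau$. Since $\|e^{-v/2}\|_{10}\le C$, it follows that
\[
\langle|\partial_\tau\hat g_\tau|^2\rangle^{1/2}\le2\big\|e^{-v/2}\big(|\nabla^2\theta|+|\nabla v||\nabla\theta|\big)\big\|_2\le C\|\partial_\tau u_\tau\|_3\big(1+\|\nabla u_\tau\|_3\big).
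\]
We have $\frac1p-\frac13=\frac15$. So for $0<\tau\le1$, the smoothing estimates for the heat semigroup on a surface give
\[
\|\nabla u_\tau\|_3\le C\tau^{-1/5}\|u\|_{W^{1,p}},\qquad\|\partial_\tau u_\tau\|_3\le C\tau^{-7/10}\|u\|_{W^{1,p}} .
\]
Hence $\langle|\partial_\tau\hat g_\tau|^2\rangle^{1/2}\le C\sqrt\delta\,\tau^{-9/10}$.

The family $\hat g_\tau$ is smooth up to $\tau=0$ because $u$ is smooth, and it is a fixed round metric for $\tau\ge\frac12$. The path $g_t=\hat g_{t^{10}}$ has all the required properties.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{D}]
Scale so that $r=1$. Then $H^2/4=1-2m_H$. Stability and \eqref{gauss} give $\Lambda(g)\ge\frac34H^2=3-6m_H$, so $\delta\le6m_H$. If $\varepsilon_0$ is small, Proposition \ref{path} provides a path to which Proposition \ref{ext} applies with $\ell=1-Cm_H>0$ and $\mathcal E(1)\le Cm_H$. The resulting extension has $m_{ADM}\le Cm_H$.

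The unit normal field of the foliation has positive divergence. By the divergence theorem the boundary is outer-minimizing, and so $m_B\le Cm_H$. The lower bound $m_H\le m_B$ is that of \cite{HI}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{E}]
If $m_H(\Sigma)>\varepsilon_0r$, the claim follows from $|\Sigma_h|\le|\Sigma|=4\pi r^2$. Otherwise, glue the extension from Theorem \ref{D} to $\Omega$ along $\Sigma$. By the divergence theorem as above, intersecting a bounded region with $\Omega$ does not increase its perimeter. So $\Sigma_h$ is outer-minimizing in the glued manifold.

We use the Riemannian Penrose inequality \cite{Br,HI}, in the version with corners proved in \cite{MM}. It states that $m_{ADM}\ge\sqrt{|\Sigma_h|/16\pi}$ for an asymptotically flat three-manifold with outer-minimizing minimal boundary $\Sigma_h$, provided that $R\ge0$ away from a surface enclosing $\Sigma_h$, across which the induced metrics and mean curvatures agree. Since $m_{ADM}\le Cm_H(\Sigma)$, the proof is complete.
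\end{proof}

\end{document}
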